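# Sharp stability of the affine chord Sobolev inequalities and of the Petty projection inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add an optimal remainder term to the chord Sobolev inequalities of Baêta and Cai, in their stronger affine form. The deficit controls the square of the distance to the extremals, with the optimal dependence on the parameter $\alpha\in[-1,n)$. The range $\alpha>n$ and the logarithmic case are also covered. For sets, we show that the affine deficit is comparable to the smallest Euclidean deficit of an affine image. At $\alpha=-1$ this gives the optimal stability exponents for the affine Sobolev–Zhang inequality and the Petty projection inequality.

## 1. Introduction

Let $n\ge2$, let $B$ be the unit ball, $\omega=|B|$, and let $\sigma$ be the uniform probability measure on $S=\partial B$. Sets are identified with their indicator functions. For $f\ge0$ and $u\in S$ put

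$$
\Psi_\alpha(f,u)=\begin{cases}
\alpha(1+\alpha)\int_0^\infty r^{\alpha-1}\|\min\{f,f(\cdot+ru)\}\|_1\,dr,&\alpha>0,\\[2pt]
\frac12|\alpha|(1+\alpha)\int_0^\infty r^{\alpha-1}\|f-f(\cdot+ru)\|_1\,dr,&-1<\alpha<0,\\[2pt]
\frac12|D_uf|(\mathbb R^n),&\alpha=-1.
\end{cases}
$$

The Euclidean and affine energies are
$$
I_\alpha(f)=\int_S\Psi_\alpha(f,u)\,d\sigma,\qquad J_\alpha(f)=\Big(\int_S\Psi_\alpha(f,u)^{n/\alpha}d\sigma\Big)^{\alpha/n}.
$$
The second is invariant under volume-preserving affine maps. For $\alpha>0$,
$$
I_\alpha(f)=\frac{\alpha(1+\alpha)}{n\omega}\iint\frac{\min\{f(x),f(y)\}}{|x-y|^{n-\alpha}}\,dx\,dy .
$$
Set
$$
q=1+\frac\alpha n,\quad p=\frac1q,\quad b_\alpha=\Psi_\alpha(B,u)=\int_{B\cap u^\perp}\big(2\sqrt{1-|y|^2}\big)^{1+\alpha}dy,\quad \kappa_\alpha=b_\alpha\omega^{-q}.
$$

### Known results

The following sharp inequalities are known:
$$I_\alpha(f)\le J_\alpha(f)\le\kappa_\alpha\|f\|_p\qquad(0<\alpha<n),\tag{1}$$
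$$I_\alpha(f)\ge J_\alpha(f)\ge\kappa_\alpha\|f\|_p\qquad(-1\le\alpha<0),\tag{2}$$
$$I_\alpha(f)\ge J_\alpha(f)\ge\kappa_\alpha\|f\|_1^q\|f\|_\infty^{1-q}\qquad(\alpha>n).\tag{3}$$
Here $f\in L^p$ in (1), $f\in W^{-\alpha,1}$ in (2) (or $f\in BV$ if $\alpha=-1$), and $f\in L^1\cap L^\infty$ in (3). In each line the second inequality is an equality exactly for multiples of indicators of ellipsoids.

The bounds for $I_\alpha$ in (1) and (3) are Theorems A and B of Baêta and Cai [BC1]. The stronger bounds for $J_\alpha$ are in [BC2]. Inequality (2) and its equality cases are due to Haddad and Ludwig [HL] for $\alpha>-1$, and to Zhang [Zh] and Wang [Wa] for $\alpha=-1$.

For the logarithmic case put
$$
L(f,u)=\int_0^\infty\Big(\frac{\|\min\{f,f(\cdot+ru)\}\|_1}{\|f\|_1}-e^{-r}\Big)\frac{dr}r,\qquad J_0(f)=\frac1n\log\int_Se^{nL(f,u)}d\sigma .
$$
Let $k_0$ be the value of $J_0$ on a ball of volume one. Theorem C of [BC1] states that $\int L(f,u)\,d\sigma\le k_0-\frac1n\int f\log f$ when $\|f\|_1=1$. By Jensen's inequality, $\int L\,d\sigma\le J_0$.

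For the *Euclidean* energies of *sets*, quadratic stability is known [FMP, F+, FP, FL]. Sharp *affine* stability has recently been proved for Sobolev inequalities with integrability exponent larger than one [FLZ, FLY]. Those results do not cover (1)–(3).

For the affine inequalities in (1)–(3), the only quantitative results I know concern $\alpha=-1$. Böröczky [Bö] proved stability of Petty's inequality for convex bodies, and Nguyen [Ng] deduced stability on $BV$. Their exponents are large multiples of $n$. For example, the form of this estimate in the recent paper [MS] has exponent $840(n+1)$.

### New results

With $\mathcal E$ ranging over all ellipsoids, define
$$
d_p(f)=\inf_{\lambda\ge0,\ \mathcal E}\frac{\int|f-\lambda1_{\mathcal E}|^p}{\int f^p},\qquad A(E)=\inf_{|\mathcal E|=|E|}\frac{|E\triangle\mathcal E|}{|E|}.
$$

**Theorem 1.** *There are constants $c_n,c_{n,\alpha}>0$ such that the following hold for nonzero $f\ge0$. In (a)–(c), $f$ belongs to the class specified above.*

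*(a) If $0<\alpha<n$, then*
$$I_\alpha(f)\le J_\alpha(f)\le\kappa_\alpha\|f\|_p\,\big(1-c_n\,\alpha(n-\alpha)\,d_p(f)^2\big).$$

*(b) If $-1\le\alpha<0$, then $J_\alpha(f)\ge\kappa_\alpha\|f\|_p\big(1+c_n|\alpha|\,d_p(f)^2\big)$.*

*(c) If $\alpha>n$, then $J_\alpha(f)\ge\kappa_\alpha\|f\|_1^q\|f\|_\infty^{1-q}\big(1+c_{n,\alpha}\,d_1(f)^2\big)$.*

*(d) If $f\in W^{\beta,1}$ for some $\beta\in(0,1)$, $\|f\|_1=1$ and $f\log f\in L^1$, then*
$$J_0(f)\le k_0-\tfrac1n\textstyle\int f\log f-c_n\,d_1(f)^2 .$$

*The exponent $2$ is optimal in every case. The factors $\alpha(n-\alpha)$ and $|\alpha|$ are optimal up to constants depending only on $n$.*

Now let $0<|E|<\infty$. When $\alpha<0$ we always assume $I_\alpha(E)<\infty$. Define
$$
\delta_\alpha(E)=\Big|\frac{J_\alpha(E)}{\kappa_\alpha|E|^q}-1\Big|,\qquad \delta^*_\alpha(E)=\inf_{T\in SL(n)}\Big|\frac{I_\alpha(TE)}{\kappa_\alpha|E|^q}-1\Big|.
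$$
By (1) and (2), $\delta_\alpha\le\delta_\alpha^*$. This can be reversed up to a constant.

**Theorem 2.** *For $\alpha\in[-1,0)\cup(0,n)$ we have $\delta_\alpha(E)\ge c_{n,\alpha}\,\delta^*_\alpha(E)$. For each $s_0\in(0,1)$ the constant can be taken uniform in $\alpha\in[-1,-s_0]$.*

Thus every Euclidean stability estimate for sets transfers to the affine inequality.

The polar projection body $\Pi^*E$ has radial function $1/\Psi_{-1}(E,\cdot)$. The deficit in Petty's projection inequality is therefore
$$
\Delta(E)=1-\frac{|E|^{n-1}|\Pi^*E|}{|B|^{n-1}|\Pi^*B|}=1-(1+\delta_{-1}(E))^{-n}.
$$
For a convex body $K$, let $d_{BM}(K)$ be the least $\log\lambda$ such that $\mathcal E\subset K-x\subset\lambda\mathcal E$ for some $x$ and some centred ellipsoid $\mathcal E$.

**Corollary 3.** *Every set of finite perimeter with $0<|E|<\infty$ satisfies $A(E)^2\le C_n\Delta(E)$. Every convex body with $\Delta=\Delta(K)\le\frac12$ satisfies*
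$$
d_{BM}(K)\le C_n\begin{cases}\Delta^{1/2},&n=2,\\ (\Delta\log(1/\Delta))^{1/2},&n=3,\\ \Delta^{2/(n+1)},&n\ge4.\end{cases}
$$
*All the powers of $\Delta$ are optimal.*

**Method.** Away from $\alpha=-1$ we integrate Christ's sharpened Riesz–Sobolev inequality [Ch] over scales, as Frank and Lieb [FL] do for Euclidean kernels. This gives nothing in the limit $\alpha\to-1$, and the main work, in Section 3, is an estimate that survives the limit.

There we calibrate each directional energy by concentric spheres. For related Euclidean uses of calibrations, see [FJ, Ca, HeL]. We then prove a Fuglede-type spectral bound [Fu, F+] for arbitrary measurable sets lying between two close concentric balls, so no regularity theory is needed. The constants are not explicit.

## 2. Sets, away from $\alpha=-1$

For $\alpha\ne0,n$, the set version of Theorem 1 is
$$
\delta_\alpha(E)\ge c\,|\alpha|\,|n-\alpha|\,A(E)^2,\tag{4}
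$$
with $c=c_n$ for $-1\le\alpha<n$ and $c=c_{n,\alpha}$ for $\alpha>n$.

Scale so that $|E|=\omega$, and let $g_E(z)=|E\cap(E+z)|$. For measurable $K$ with $|K|=\omega$ put
$$R_K(r)=\int_{rB}g_B-\int_{rK}g_E .$$
The Riesz rearrangement inequality gives $R_K\ge0$. Christ's theorem [Ch, Theorem 1], applied to the triple $(E,-E,rK)$, gives for $1\le r\le\frac32$
$$
R_K(r)\ge c_n\inf_{T\in SL(n),\,x,\,y}\max\{|E\triangle(x+TB)|,\ |K\triangle(y+TB)|\}^2.\tag{5}
$$
Its hypothesis holds because the radii $(1,1,r)$ satisfy the triangle inequalities with a uniform margin.

If $K$ is star-shaped with radial function $\rho$, and $\alpha>-1$, then
$$
b_\alpha-\int_S\rho^{n-\alpha}\Psi_\alpha(E,\cdot)\,d\sigma=\frac{\alpha(1+\alpha)(n-\alpha)}{n\omega}\int_0^\infty r^{\alpha-n-1}R_K(r)\,dr.\tag{6}
$$
Indeed, the integral over $S$ equals $\frac{|\alpha|(1+\alpha)}{n\omega}\int g_E(z)\|z\|_K^{\alpha-n}dz$, with $\omega-g_E$ in place of $g_E$ if $\alpha<0$. If $\alpha<n$, insert
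$$\|z\|_K^{\alpha-n}=|n-\alpha|\int_0^\infty r^{\alpha-n-1}1_{rK}(z)\,dr.$$
If $\alpha>n$, use the same formula with $1-1_{rK}$, together with $\int g_E=\omega^2$. Subtracting the result from the one for $E=K=B$ gives (6).

**Proof of (4) for $\alpha\ge-\frac12$.** We may assume $J_\alpha(E)<\infty$. Take $\rho=(\Psi_\alpha(E,\cdot)/J_\alpha(E))^{1/\alpha}$. Then $K=-K$, $|K|=\omega$, and the left side of (6) is $b_\alpha-J_\alpha(E)$. By (5),
$$b_\alpha\delta_\alpha(E)\ge c_n(1+\alpha)|\alpha||n-\alpha|A(E)^2.$$
Since $b_\alpha$ is bounded on $[-1,n]$, the claim follows. ∎

**Proof of Theorem 2 for $0<\alpha<n$.** Keep this $K$, write $\delta=\delta_\alpha(E)$, and let constants depend on $n$ and $\alpha$. We may assume $\delta>0$, since otherwise $E$ is an ellipsoid.

Translating $E$, or applying one element of $SL(n)$ to both $E$ and $K$, leaves $R_K$ unchanged. By (5) and (6) we may thus assume
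$$|E\triangle B|+|K\triangle(y+B)|\le C\sqrt\delta.$$
As $K=-K$, we have $|B\triangle(B+y)|\le|(B-y)\triangle(B+y)|\le C\sqrt\delta$. Hence $|K\triangle B|\le C\sqrt\delta$.

The function $g_B$ is radially decreasing and $\|g_E-g_B\|_\infty\le2|E\triangle B|$. Therefore
$$
R_B(r)-R_K(r)=\int(1_{rK}-1_{rB})g_E\le\int(1_{rK}-1_{rB})(g_E-g_B)\le Cr^n\delta .
$$
So $\int_0^3r^{\alpha-n-1}R_B\,dr\le C\delta$. For $r\ge2$, the function $R_B(r)=\int_{|z|>r}g_E$ is nonincreasing. Hence the integral over $(3,\infty)$ is at most $C$ times the integral over $(2,3)$. Now (6) with $\rho=1$ gives $b_\alpha-I_\alpha(E)\le C\delta$. ∎

## 3. Sets, uniformly up to $\alpha=-1$

**Proposition 4.** *Let $s_0\in(0,1)$. For $s\in[s_0,1]$,*
$$\delta^*_{-s}(E)+A(E)^2\le C(n,s_0)\,\delta_{-s}(E).$$

This completes the proofs of (4) and Theorem 2.

In this section $\alpha=-s$, with $s\in[s_0,1)$ unless stated otherwise, and constants depend only on $n$ and $s_0$. Write $b=b_{-s}$, and let $\psi_f(z)=\Psi_{-s}(f,z)/b$, defined by the same formula for all $z\in\mathbb R^n$. Put
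$$
\mathcal M(\psi)=\Big(\int\psi^{-n/s}d\sigma\Big)^{-s/n},\qquad P(f)=\int\psi_f\,d\sigma,\qquad Q(f)=\mathcal M(\psi_f).
$$
Then $P(E)=\gamma\int_E\int_{E^c}|x-y|^{-n-s}$ with $\gamma=s(1-s)/(n\omega b)$, and (2) reads
$$
P(f)\ge Q(f)\ge\Big(\omega^{-1}\int f^p\Big)^q,\qquad q=1-\frac sn.\tag{7}
$$

### 3.1 Preliminaries and compactness

Let $|E|=\omega$ and $P(E)<\infty$. The function $\psi_E$ is even, $s$-homogeneous, subadditive, and positive away from $0$. Also $\psi_{TE}=\psi_E\circ T^{-1}$ for $T\in SL(n)$. Averaging $\psi_E(u)\le\psi_E(z)+\psi_E(u-z)$ over $z\in B$ gives
$$
|\psi_E(z)-\psi_E(z')|\le\psi_E(z-z')\le CP(E)|z-z'|^s.\tag{8}
$$
Applied to $TE$, this shows that $P(TE)\to\infty$ as $T\to\infty$ in $SL(n)$. So $P(TE)$ attains its minimum. We say $E$ is in *minimal position* if the identity is a minimizer.

Choose $z_1,\dots,z_n$ in the compact set $\{\psi_E\le1\}$ with maximal determinant. Then
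$$\max|a_i|^s\le\psi_E\Big(\sum a_iz_i\Big)\le n\max|a_i|^s.$$
So $\max_S\psi_{TE}\le n^{3/2}\min_S\psi_{TE}$ for some $T$, and
$$
\min_TP(TE)\le n^{3/2}Q(E).\tag{9}
$$

We need two more elementary estimates. First, let $\zeta:\mathbb R^n\to[0,1]$ be $\ell$-Lipschitz and let $F$ be measurable. Writing $\partial f=f(x)-f(y)$, we have
$$|\partial(\zeta1_F)|+|\partial((1-\zeta)1_F)|=|\partial1_F|+2\cdot1_F(x)1_F(y)|\partial\zeta|.$$
Since $s(1-s)\int_0^\infty r^{-1-s}\min\{1,\ell r\}\,dr=\ell^s$, it follows that on $S$
$$
\psi_{\zeta1_F}+\psi_{(1-\zeta)1_F}\le\psi_F+C\ell^s|F\cap\{\zeta>0\}|.\tag{10}
$$

Second, $d(r)=\frac12\|1_E-1_E(\cdot+ru)\|_1$ satisfies $d(2^{-i}r)\ge2^{-i}d(r)$. Summing over dyadic intervals gives, for every $h>0$,
$$
b\,\psi_E(u)\ge\frac{s(1-s)}{1-2^{s-1}}\int_h^{2h}\frac{d(r)}{r^{1+s}}dr\ge\frac s{\log2}\int_h^{2h}\frac{d(r)}{r^{1+s}}dr.\tag{11}
$$
Average $d(h)\le d(r)+d(r+h)$ over $r\in[h,2h]$, and use (11) for $h$ and $2h$. With (8) this gives
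$$
\|1_E-1_E(\cdot+z)\|_1\le CP(E)|z|^s.\tag{12}
$$

**Lemma 5.** *Let $s_j\in[s_0,1)$, and let $E_j$ have volume $\omega$ and be in minimal position for $s_j$. Suppose $Q(E_j)\to1$. After passing to a subsequence and translating, $|E_j\triangle B|\to0$ and $\psi_{E_j}\to1$ uniformly on $S$.*

*Proof.* By (9), $P(E_j)$ is bounded. By (8) we may assume that $s_j\to s\in[s_0,1]$ and $\psi_{E_j}\to\psi$ locally uniformly.

By (12), for a small fixed $h$,
$$\int_{E_j}|E_j\cap(x+hB)|\,dx=\int_{hB}g_{E_j}\ge\frac\omega2|hB|.$$
So after translations $|E_j\cap hB|\ge\frac12|hB|$. By (12) and the Kolmogorov–Riesz theorem, we may assume $E_j\to E$ in $L^1_{\rm loc}$, where $|E|=\lambda\omega$ and $0<\lambda\le1$.

We claim $\psi\ge\psi_E$, the latter taken with the limit parameter $s$. For $s<1$ this is Fatou's lemma. For $s=1$, apply Fatou's lemma in (11) and then let $h\to0$, using $d(r)/r\to\frac12|D_u1_E|(\mathbb R^n)$ as $r\to0$. In particular $P(E)<\infty$ and $\psi>0$ on $S$, so $\mathcal M(\psi)=1$.

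Apply (10) to $E_j$, with $\zeta=1$ on $RB$, $\zeta=0$ off $2RB$ and $\ell=1/R$. The mean $\mathcal M$ is monotone and superadditive. So (7) gives, as $j\to\infty$,
$$
\mathcal M(\psi+CR^{-s})\ge(|E\cap RB|/\omega)^q+(1-|E\cap2RB|/\omega)^q .
$$
Letting $R\to\infty$ yields $1\ge\lambda^q+(1-\lambda)^q$. Since $q<1$, we get $\lambda=1$. Thus $E_j\to E$ in $L^1$ and $1\le Q(E)\le\mathcal M(\psi)=1$.

It follows that $\psi=\psi_E$. By the equality case of (2), $E=x+TB$ with $T\in SL(n)$, so $\psi(z)=|T^{-1}z|^s$. Minimal position passes to the limit and gives
$$\int\psi\,d\sigma\le\int\psi\circ T\,d\sigma=1=\mathcal M(\psi).$$
By the equality case of Jensen's inequality, $\psi\equiv1$ on $S$. Hence $E$ is a ball. ∎

### 3.2 A directional calibration

Let $\mathcal C$ be the integral operator on $S$ with kernel proportional to $|u\cdot\theta|^{-s}$, normalized by $\mathcal C1=1$. It is self-adjoint, contracts $L^\infty$, and annihilates odd functions. Its eigenvalue on spherical harmonics of degree $2k$ is classical (see [Ru]):
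$$
(-1)^k\prod_{i=0}^{k-1}\frac{s+2i}{n-s+2i}.\tag{13}
$$
For $k\ge1$ its modulus is at most $s/(n-s)$.

For a set $F$ of finite measure define
$$
V_F(\theta)=(n-s)\int_{\mathbb R}1_F(e^t\theta)e^{(n-s)t}dt,\qquad W(F)=\frac{n-s}{n\omega}\int_{F\triangle B}\big|1-|x|^{-s}\big|\,dx,
$$
$$
X(F)=2\gamma\iint_{|x|<|y|}\frac{1_{F^c}(x)1_F(y)}{|x-y|^{n+s}}\,dx\,dy .
$$

**Lemma 6.** *We have $\psi_F=\mathcal CV_F+e_F$ on $S$, where $e_F\ge0$ and $\int e_F\,d\sigma=X(F)$. Consequently*
$$
P(F)-1=X(F)-W(F)+q\,(|F|/\omega-1).\tag{14}
$$

*Proof.* Start from
$$
\psi_F(u)=\frac{s(1-s)}{2b}\int_{\mathbb R}\int1_F(x)1_{F^c}(x+ru)\,|r|^{-1-s}dx\,dr .
$$
Replace $|r|^{-1-s}$ by the integrable kernel $k(r)=\min\{|r|^{-1-s},M\}$, and insert the almost everywhere identity
$$1=\operatorname{sgn}(|x+ru|-|x|)+2\cdot1_{\{|x+ru|<|x|\}}.$$
In the term with the sign we may replace $1_{F^c}$ by $1$, since the difference vanishes by antisymmetry. Moreover,
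$$\int_{\mathbb R} k(r)\operatorname{sgn}(|x+ru|-|x|)\,dr=2\int_{2|x\cdot u|}^\infty k(r)\,dr.$$
As $M\to\infty$, this term therefore increases to $\frac{1-s}b\int_F|2x\cdot u|^{-s}dx$. The other term increases to a function $e_F\ge0$ with mean $X(F)$.

In polar coordinates the first term is a constant multiple of $\mathcal CV_F$. Taking $F=B$ shows that the constant is $1$. Integrating over $S$ gives $P(F)=\frac{n-s}{n\omega}\int_F|x|^{-s}dx+X(F)$, which is (14). ∎

### 3.3 A spectral bound without regularity

Suppose $e^{-a}B\subset F\subset e^aB$. Put $w_F(t,\theta)=(1_F-1_B)(e^t\theta)$ and
$$
v(\theta)=\int w_F\,dt,\qquad U=\iint t\,w_F\,dt\,d\sigma=\iint|t|\,|w_F|\,dt\,d\sigma .
$$
Let $v=\sum v_k$ be the expansion in spherical harmonics, and $v_{\ge4}=\sum_{k\ge4}v_k$. The norm $\|\cdot\|$ is that of $L^2(\sigma)$.

**Lemma 7.** *There is $a=a(n,s_0)>0$ such that every measurable $F$ with $e^{-a}B\subset F\subset e^aB$ satisfies $W(F)\le CU$ and*
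$$
X(F)-W(F)\ge s(n+s)\Big(\tfrac12U+\|v_{\ge4}\|^2-\|v_0\|^2-\|v_1\|^2\Big).
$$

*Proof.* Let $\eta>0$ be small. We choose $h=h(n,s_0,\eta)\le\frac12$ in Step 3 and set $a=\eta h/2$. In polar coordinates,
$$
W(F)=(n-s)\iint|w_F|\,|1-e^{-st}|\,e^{nt}dt\,d\sigma\le(1+C\eta)\,s(n-s)\,U.\tag{15}
$$

*Step 1: subadditivity along spirals.* Let $(\theta_0,\xi)$ be a uniformly distributed orthonormal pair, and $\theta_\phi=\theta_0\cos\phi+\xi\sin\phi$. Define
$$
D(\tau,\phi)=\mathbb E\int1_{F^c}(e^t\theta_0)\,1_F(e^{t+\tau}\theta_\phi)\,dt,\qquad G(\phi)=\phi^{-2}\int_0^{\eta\phi}D(\tau,\phi)\,d\tau .
$$
The pairs $(\theta_0,\theta_\phi)$ and $(\theta_\phi,\theta_{2\phi})$ have the same law, and
$$1_{F^c}(x)1_F(z)\le1_{F^c}(x)1_F(y)+1_{F^c}(y)1_F(z).$$
Hence $D(2\tau,2\phi)\le2D(\tau,\phi)$, and so
$$G(2\phi)\le G(\phi).\tag{16}$$

Let $x=e^t\theta$ and $y=e^{t+\tau}\theta'$, where $\theta,\theta'$ make an angle $\phi$. Then
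$$|x-y|^2=4e^{2t+\tau}\big(\sinh^2\tfrac\tau2+\sin^2\tfrac\phi2\big).$$
Only $t,t+\tau\in[-a,a]$ contribute to $X(F)$. Keeping only $0<\tau<\eta\phi$, we get
$$
X(F)\ge(1-C\eta)\int_0^\pi G\,d\nu,\qquad d\nu=\frac{2\gamma(n\omega)^2\phi^2}{(2\sin\frac\phi2)^{n+s}}\,d\nu_0 .\tag{17}
$$
Here $d\nu_0=c\sin^{n-2}\phi\,d\phi$ is the law of the angle between two independent uniform points of $S$. The measure $\nu$ has mass at most $C$. On $(0,1]$ its density is at least $c(1-s)\phi^{-s}$.

*Step 2: an exact formula for $\phi\ge h$.* For such $\phi$ we have $\eta\phi\ge2a$, so $\phi^2G(\phi)=\int_0^\infty D\,d\tau$. Substitute $1_F=1_{\{t<0\}}+w_F$ and $1_{F^c}=1_{\{t>0\}}-w_F$. The terms linear in $w_F$ add up to $U$. Since $\theta_0$ and $\theta_\phi$ are exchangeable, the quadratic term is half the corresponding integral over all $\tau\in\mathbb R$. Thus, for every $\phi$,
$$
\int_0^\infty D(\tau,\phi)\,d\tau=U-\tfrac12\mathbb E\,v(\theta_0)v(\theta_\phi).
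$$
Taking $\phi=0$ shows that $N:=U-\frac12\|v\|^2\ge0$.

Let $Z_k(\phi)$ be the zonal harmonic of degree $k$ with $Z_k(0)=1$. Put $G_k=(1-Z_k)/\phi^2$ and $G_\infty=\phi^{-2}$. The Funk–Hecke formula gives
$$
G=NG_\infty+\tfrac12\sum_k\|v_k\|^2G_k\qquad\text{on }[h,\pi].
$$
Let $\phi_h$ be the least number $2^i\phi$, $i\ge0$, that is at least $h$. Put $\Lambda_k(h)=\int G_k(\phi_h)\,d\nu(\phi)$. By (16) and (17),
$$
X(F)\ge(1-C\eta)\Big(\Lambda_\infty(h)N+\tfrac12\sum_k\Lambda_k(h)\|v_k\|^2\Big).\tag{18}
$$

*Step 3: the eigenvalues.* The numbers $\Lambda_k=\int G_k\,d\nu$ equal $\gamma n\omega\lambda_k^s$, where $\lambda^s_k$ are the eigenvalues of the operator
$$Y\mapsto2\,\mathrm{p.v.}\!\int_S\frac{Y(\cdot)-Y(y)}{|\cdot-y|^{n+s}}\,d\mathcal H^{n-1}(y).$$
These are computed in [F+, Section 2]. In our normalization $\Lambda_0=0$, $\Lambda_1=s(n-s)$, and $\Lambda_k$ is an affine function of $\Gamma(k+\frac{n+s}2)/\Gamma(k+\frac{n-2-s}2)$. Equivalently,
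$$
\Lambda_{k+1}-\Lambda_k=s(n-s)\prod_{i=0}^{k-1}\frac{n+s+2i}{n-s+2i}.
$$
In particular $\Lambda_k$ is increasing, and
$$\Lambda_k-\Lambda_1\ge(k-1)\,s(n+s)\qquad(k\ge0).\tag{19}$$

We claim that $h$ can be chosen independently of $s$ so that
$$
\Lambda_k(h)\ge\Lambda_{\min\{k,4\}}-\eta\qquad(0\le k\le\infty).\tag{20}
$$
If $Y$ is a harmonic of degree $k$ with $\|Y\|=1$, then $1-Z_k(\phi)=\frac12\mathbb E|Y(\theta_0)-Y(\theta_\phi)|^2$. The triangle inequality gives $G_k(2\phi)\le G_k(\phi)$, which also holds for $k=\infty$. So for $h\le\rho\le\frac12$,
$$
\Lambda_k(h)\ge\Lambda_k(\rho)\ge c(1-s)\sum_{i\ge0}2^{-i(1-s)}\int_\rho^{2\rho}G_k\,d\phi\ge c\int_\rho^{2\rho}G_k\,d\phi .
$$
The $Z_k$ are uniformly bounded and orthogonal in $L^2(\nu_0)$, so they tend weakly to $0$. Hence the last integral tends to $1/(2\rho)$, its value for $k=\infty$.

Since $\Lambda_4\le C$, we can fix $\rho$ and then $k_1$, independently of $s$, so that (20) holds for all $k>k_1$ and $h\le\rho$. For the finitely many $k\le k_1$, the function $G_k$ extends continuously to $0$. Thus
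$$|\Lambda_k(h)-\Lambda_k|\le C\operatorname{osc}_{[0,2h]}G_k\le\eta$$
for small $h$. This proves (20).

*Step 4.* Combine (15), (18), (20) and then (19), using $U=N+\frac12\sum\|v_k\|^2$:
$$
\begin{aligned}
X(F)-W(F)&\ge(\Lambda_4-\Lambda_1)N+\tfrac12\sum_k(\Lambda_{\min\{k,4\}}-\Lambda_1)\|v_k\|^2-C\eta U\\
&\ge s(n+s)\big(U+\|v_{\ge4}\|^2-\|v_0\|^2-\|v_1\|^2\big)-C\eta U .
\end{aligned}
$$
Here $C$ does not depend on $\eta$. Choose $\eta$ with $C\eta\le s_0n/2$. ∎

### 3.4 Proof of Proposition 4

Suppose that no constant works for all $s\in[s_0,1)$. Then there are $s_j$ and sets $E_j$ of volume $\omega$, in minimal position, with $\delta^*+A^2>j\delta$. By (9), $\delta^*+A^2\le C(1+\delta)$, so $\delta\to0$. Apply Lemma 5.

Translate $E_j$ so that $y\mapsto\int_{E_j}e^{-|x-y|^2}dx$ is maximal at $0$. These translations tend to $0$, because the functions converge uniformly to the one for $B$, which is strictly radially decreasing. We drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$. We have
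$$
|E\triangle B|\to0,\qquad\|\psi_E-1\|_{L^\infty(S)}\to0,\qquad\int_Exe^{-|x|^2}dx=0 .\tag{21}
$$
Put $\varepsilon=P(E)-1=\delta^*$, $X=X(E)$ and $W=W(E)$. By (14), $X=\varepsilon+W$. Every measurable set $Z$ satisfies $\int_Z|x|^{-s}dx\le C|Z|^q$. Hence $W\to0$ and $X\to0$.

*Step 1: the mass away from the sphere is negligible.* For $a>0$ let
$$m(a)=\big|\{x\in E\triangle B:|\log|x||>a\}\big|.$$
Clearly $m(a)\le C_aW$. We claim that
$$
m(2a)^q\le C_a(\varepsilon+m(a)).\tag{22}
$$
First use (10) with $F=E$, where $\zeta=0$ on $e^aB$ and $\zeta=1$ off $e^{2a}B$. Integrating over $S$ and applying (7) to both terms gives
$$
(|E\setminus e^{2a}B|/\omega)^q+1-m(a)/\omega\le1+\varepsilon+C_am(a).
$$
Next use (10) with $F=E^c$, where $\zeta=1$ on $e^{-2a}B$ and $\zeta=0$ off $e^{-a}B$. We have $P(E^c)=P(E)$ and $P((1-\zeta)1_{E^c})=P(1_E+\zeta1_{E^c})\ge1$. Therefore
$$(|e^{-2a}B\setminus E|/\omega)^q\le\varepsilon+C_am(a).$$
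This proves (22).

Now fix $a$ as in Lemma 7. Applying (22) with $a/2$ gives $m(a)\le CX^p$, where $p\ge n/(n-s_0)>1$. Applying it once more with $a$, we obtain
$$
m(a)=o(X),\qquad m(2a)^q\le C\varepsilon+o(X).\tag{23}
$$

*Step 2: truncation.* Let $E'=E\cup e^{-a}B$ and $F=E'\cap e^aB$. Recall that $P(F_1\cup F_2)+P(F_1\cap F_2)\le P(F_1)+P(F_2)$. With (7), this gives
$$
P(E')\le P(E)+P(e^{-a}B)-P(E\cap e^{-a}B)\le P(E)+Cm(a),
$$
$$
P(F)\le P(E')+P(e^aB)-P(E'\cup e^aB)\le P(E').
$$
Also $||F|-\omega|\le m(a)$. So (14) and (23) imply
$$X(F)-W(F)\le\varepsilon+o(X).\tag{24}$$

Let $v$ and $U$ be associated with $F$, and put $w(t,\theta)=(1_E-1_B)(e^t\theta)$. Then $v=\int_{-a}^aw\,dt$. Each of the three functions $\chi(t)=1,\ e^{-st},\ e^{t+1-e^{2t}}$ satisfies
$$|\chi(t)e^{nt}-1_{\{|t|\le a\}}|\le C|1-e^{-st}|e^{nt}.$$
Therefore
$$
\Big\|\int w\,\chi\,e^{nt}dt-v\Big\|_{L^1(\sigma)}\le CW.\tag{25}
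$$
The first choice of $\chi$ and $|E|=\omega$ give $\|v_0\|\le CW$. The third choice and the last condition in (21) give $\|v_1\|\le CW$. As $W^2=o(X)$, Lemma 7 and (24) yield
$$
s(n+s)\big(\tfrac12U+\|v_{\ge4}\|^2\big)\le\varepsilon+o(X).\tag{26}
$$
By (23) and (26),
$$W\le W(F)+Cm(a)+Cm(2a)^q\le C\varepsilon+o(X).$$
Since $X=\varepsilon+W$, we conclude that $W\le X\le C\varepsilon$ for large $j$. At least half of $E\triangle B$ lies at distance at least $c|E\triangle B|$ from $S$. Hence
$$
A(E)^2\le C|E\triangle B|^2\le CW\le C\varepsilon.\tag{27}
$$

*Step 3: the variance of $\psi_E$.* Let $\tilde\psi=\psi_E-P(E)$. A change of variables gives
$$P(TE)=\int\psi_E(u)|Tu|^{-n-s}d\sigma.$$
Differentiating at the minimizer $T=\mathrm{Id}$ shows that $\psi_E$ is orthogonal to the harmonics of degree $2$. Since $\tilde\psi$ is also even and has mean zero, it contains only degrees $\ge4$. Moreover, $\|\mathcal C\tilde\psi\|_\infty\le\|\tilde\psi\|_\infty=o(1)$.

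By Lemma 6, (25) with $\chi=e^{-st}$, and (13),
$$
\begin{aligned}
\|\tilde\psi\|^2&=\langle\mathcal C\tilde\psi,V_E-1\rangle+\langle\tilde\psi,e_E\rangle\\
&=(n-s)\langle\mathcal C\tilde\psi,v\rangle+o(W+X)\le s\|\tilde\psi\|\,\|v_{\ge4}\|+o(\varepsilon).
\end{aligned}
$$
Together with (26), this gives
$$\|\tilde\psi\|^2\le s^2\|v_{\ge4}\|^2+o(\varepsilon)\le\frac s{n+s}\,\varepsilon+o(\varepsilon).$$
Since $\tilde\psi\to0$ uniformly, Taylor expansion of $\mathcal M(P(E)+\tilde\psi)$ gives
$$
\delta=Q(E)-1=\varepsilon-\frac{n+s}{2s}(1+o(1))\|\tilde\psi\|^2\ge\big(\tfrac12-o(1)\big)\varepsilon .
$$
With (27), this contradicts $\varepsilon+A^2>j\delta$.

*Step 4: the case $s=1$.* Let $E$ have finite perimeter and volume $\omega$. The quotient $d(r)/r$ is at most $\min\{\Psi_{-1}(E,u),\omega/r\}$, and it tends to $\Psi_{-1}(E,u)$ as $r\to0$. Hence $\Psi_{-s}(E,\cdot)\to\Psi_{-1}(E,\cdot)>0$ boundedly on $S$ as $s\uparrow1$. By (8) the convergence is uniform and the minimizing maps $T$ stay bounded. Thus $\delta_{-s}\to\delta_{-1}$ and $\delta^*_{-1}\le\liminf\delta^*_{-s}$, so the estimate passes to the limit. ∎

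## 4. From sets to functions

Write $E_t=\{f>t\}$ and $\mu(t)=|E_t|$. Set $A(E_t)=0$ if $\mu(t)=0$.

**Lemma 8.** *Let $p\in[\frac12,2]$, $q=1/p$, $f\ge0$ and $\int f^p=1$. Put*
$$\Theta=\iint f(x)^p\big(f(y)^p-f(x)^p\big)_+\,dx\,dy.$$

*(i) If $q\ne1$, then $\dfrac{1-\int_0^\infty\mu^q\,dt}{q-1}\ge\dfrac\Theta2$.*

*(ii) If $q=1$ and $f\log f\in L^1$, then $\int_0^\infty\mu\log\mu\,dt+\int f\log f\le-\Theta$.*

*(iii) With an absolute constant $C$, we have $d_p(f)^2\le C\big(\Theta+\int_0^\infty\mu^qA(E_t)^2dt\big)$.*

*Proof.* Let $H(t)=\int\min\{f,t\}^p$. It increases from $0$ to $1$, and $H'=pt^{p-1}\mu$. On $\{\mu>0\}$ put $z=t^p\mu/H\in(0,1]$. Then $\mu^q\,dt=z^{q-1}d(H^q)$ and $(1-z)H=\int_{\{f\le t\}}f^p$. Since $H^{q-2}\ge1$,
$$
\int(1-z)\,d(H^q)\ge q\int\Big(\int_{\{f\le t\}}f^p\Big)dH(t)=q\Theta .
$$
Now (i) follows from $(1-z^{q-1})/(q-1)\ge1-z$.

For (ii), note that $\int\mu\log t\,dt=\int f\log f-1$ and $\int\log H\,dH=-1$. So the left side of (ii) equals $\int\log z\,dH\le-\int(1-z)\,dH$.

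For (iii) we may assume $\Theta\le\frac18$, since $d_p\le1$. Let $g=f^p$, and let $\lambda>0$ be a median of $g$ for the probability measure $g\,dx$. Restricting $\Theta$ to $g(x)\le\lambda$ gives $\int(g-\lambda)_+\le2\Theta$. Hence
$$\lambda|\{g\ge\lambda\}|\ge\tfrac12-2\Theta\ge\tfrac14.$$
Restricting $\Theta$ to $g(y)\ge\lambda$ now gives $\int g\,(1-g/\lambda)_+\le4\Theta$.

Let $\tau=\lambda^q$ and $t\in[\tau/4,\tau/2]$. Then $\frac1{16}\le t^p/\lambda\le\frac34$, and $\frac14\le\lambda\mu(t)\le16$. On $\{g\le\lambda\}$ we have $|g-\lambda1_{E_t}|\le16g(1-g/\lambda)$. Therefore $\|g-\lambda1_{E_t}\|_1\le66\,\Theta$.

For $x,y\ge0$ and $p\ge\frac12$ we have $|x-y|^{2p}\le2|x^p-y^p|\max\{x,y\}^p$. By Cauchy–Schwarz, $\int|f-\tau1_{E_t}|^p\le C\sqrt\Theta$. Hence
$$d_p(f)\le C\sqrt\Theta+32A(E_t).$$
Square this and average over $[\tau/4,\tau/2]$ against $\mu^q\,dt$. That interval has mass at least $\frac\tau4(4\lambda)^{-q}\ge\frac1{64}$, so (iii) follows. ∎

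**Proof of the inequalities in Theorem 1.** The layer-cake and coarea formulas give
$$\Psi_\alpha(f,u)=\int_0^\infty\Psi_\alpha(E_t,u)\,dt.$$
By Minkowski's inequality, $J_\alpha(f)\le\int J_\alpha(E_t)\,dt$ if $0<\alpha<n$. The reverse inequality holds if $\alpha<0$ or $\alpha>n$.

*(a), (b).* Normalize $\|f\|_p=1$. In case (a), (4) and Lemma 8(i) give
$$
\frac{J_\alpha(f)}{\kappa_\alpha}\le\int\mu^q\big(1-\delta_\alpha(E_t)\big)dt\le1-\frac\alpha{2n}\Theta-c_n\alpha(n-\alpha)\int\mu^qA(E_t)^2dt .
$$
In case (b) they give
$$\frac{J_\alpha(f)}{\kappa_\alpha}\ge1+\frac{|\alpha|}{2n}\Theta+c_n|\alpha|\int\mu^qA(E_t)^2dt.$$
Lemma 8(iii) finishes both cases.

*(c).* By scaling, assume $\|f\|_1=\|f\|_\infty=1$, so that $\int_0^1\mu=1$. Put $\Sigma=\int_0^1(\mu-1)^2$. Since $q>2$, we have $\int\mu^q\ge(\int\mu^2)^{q/2}\ge1+\Sigma$. By (4),
$$J_\alpha(f)/\kappa_\alpha\ge1+\Sigma+c\int\mu^qA(E_t)^2dt.$$
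For $t\in(0,1)$,
$$\|f-1_{E_t}\|_1=\int_0^1|\mu(r)-\mu(t)|\,dr\le\sqrt\Sigma+|\mu(t)-1|.$$
Also $\mu\le\mu^{q/2}+\frac q2|\mu-1|$ and $A\le2$. Therefore
$$d_1(f)\le\sqrt\Sigma+(1+q)|\mu(t)-1|+\mu(t)^{q/2}A(E_t).$$
Squaring and integrating over $(0,1)$ proves (c).

*(d).* Let $1_E\in W^{\beta,1}$. For $\alpha>0$,
$$
\frac{\Psi_\alpha(E,u)}{(1+\alpha)|E|}=\Gamma(1+\alpha)+\alpha\int_0^\infty r^{\alpha-1}\Big(\frac{g_E(ru)}{|E|}-e^{-r}\Big)dr .
$$
As $\alpha\downarrow0$, the lower limit of the last integral is at least $L(E,u)$. This follows from dominated convergence on $(0,1)$, using (12), and from Fatou's lemma on $(1,\infty)$. For bounded $E$ the integral converges uniformly to $L(E,u)$.

Let $E^\star$ be the centred ball of volume $|E|$. Raise (4), in the form $J_\alpha(E)/J_\alpha(E^\star)\le1-c_n\alpha(n-\alpha)A(E)^2$, to the power $n/\alpha$. Letting $\alpha\downarrow0$ and using Fatou's lemma on $S$, we get
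$$
J_0(E)\le J_0(E^\star)-c_nA(E)^2=k_0+\tfrac1n\log|E|-c_nA(E)^2 .
$$
The equality follows from scaling and Frullani's integral.

Finally, $L(f,u)=\int L(E_t,u)\mu(t)\,dt$. Fubini's theorem applies here because $f\in W^{\beta,1}$ makes the negative parts integrable. The functional $L\mapsto\log\int e^{nL}d\sigma$ is convex and $\mu\,dt$ is a probability measure. Hence
$$
J_0(f)\le\int J_0(E_t)\,\mu\,dt\le k_0+\tfrac1n\int\mu\log\mu\,dt-c_n\int\mu A(E_t)^2dt .
$$
Now apply Lemma 8(ii) and (iii). ∎

## 5. Optimality and the Petty inequality

**Optimality in Theorem 1.** For $0<\epsilon\le\frac12$ let
$$B_\epsilon=\{x+\epsilon\cos(x_1)e_n:x\in B\}.$$
This set has volume $\omega$.

We first bound its distance from ellipsoids. Write $x=(x',x_n)$. Over $|x'|\le\frac12$, the vertical chords of $B_\epsilon$ have length at least $1$ and midpoints at height $\epsilon\cos x_1$. The midpoints of the vertical chords of an ellipsoid lie on the graph of an affine function. Therefore, for every ellipsoid,
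$$
|B_\epsilon\triangle\mathcal E|\ge\epsilon\inf_{l\text{ affine}}\int_{|x'|\le1/2}\min\{1,|\cos x_1-l(x')|\}\,dx'=c_n\epsilon .
$$
The infimum is positive because the affine functions are closed under convergence in measure. Considering $\lambda<\frac12$ and $\lambda\ge\frac12$ separately shows that, for $p\le2$,
$$\int|1_E-\lambda1_{\mathcal E}|^p\ge\tfrac14\min\{|E|,|E\triangle\mathcal E|\}.$$
Thus $d_p(B_\epsilon)\ge c_n\epsilon$ and $A(B_\epsilon)\ge c_n\epsilon$.

Next we bound the deficit. The set $B_{-\epsilon}$ is a mirror image of $B_\epsilon$. So for $\alpha>-1$,
$$|I_\alpha(B_\epsilon)-b_\alpha|=\frac{|\alpha|(1+\alpha)}{n\omega}\Big|\iint k_\epsilon\Big|,$$
where
$$
k_\epsilon(x,y)=\tfrac12\sum_\pm|x-y\pm\epsilon(\cos x_1-\cos y_1)e_n|^{\alpha-n}-|x-y|^{\alpha-n}.
$$
The integral is over $B\times B^c$ if $\alpha<0$, and over $B\times B$ if $\alpha>0$. Taylor's theorem gives
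$$|k_\epsilon|\le C|n-\alpha|\,\epsilon^2\,|x-y|^{\alpha-n}\min\{1,|x-y|^{-2}\}.$$
For $0<\alpha\le\frac12$, integrating first in $y_n$ shows that $\int_{\mathbb R^n}k_\epsilon\,dy=0$. So we may integrate over $B\times B^c$ for all $\alpha\le\frac12$, which gives
$$
\Big|\iint k_\epsilon\Big|\le C\epsilon^2\Big(\int_0^1r^\alpha dr+\int_1^\infty r^{\alpha-3}dr\Big)\le\frac{C\epsilon^2}{1+\alpha}.
$$
For $\alpha>\frac12$ we integrate the bound over $B\times B$. In all cases
$$\delta_\alpha(B_\epsilon)\le\delta^*_\alpha(B_\epsilon)\le C|\alpha||n-\alpha|\,\epsilon^2,$$
with $C=C_n$ for $\alpha<n$. The corresponding bounds for $\alpha=-1$ and for $J_0$ follow from the limits taken in Sections 3.4 and 4. This proves all the optimality claims in Theorem 1. ∎

**Proof of Corollary 3.** We have $\Delta\ge c_n\min\{\delta_{-1},1\}$, so the first claim follows from Proposition 4.

For the second we may assume that $\Delta$ is small, since $d_{BM}\le\log n$ by John's theorem. The energy $I_{-1}$ is a constant multiple of the perimeter. By Theorem 2, $K$ has an affine image $K'$ of volume $\omega$ and barycentre $0$ with
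$$\varepsilon:=\operatorname{Per}(K')/\operatorname{Per}(B)-1\le C_n\Delta.$$
Fuglede's theorem for convex bodies [Fu] states that, for small $\varepsilon$, we have $(1-d)B\subset K'\subset(1+d)B$. Here $d$ is at most $C_n$ times $\varepsilon^{1/2}$, $(\varepsilon\log(1/\varepsilon))^{1/2}$ or $\varepsilon^{2/(n+1)}$, for $n=2$, $n=3$ or $n\ge4$ respectively. This gives the bound on $d_{BM}$.

The sets $B_\epsilon$ show that the estimate for $A$ is optimal. They are convex for small $\epsilon$, and $A\le C_nd_{BM}$, so they also settle $d_{BM}$ for $n=2$.

For $n\ge3$ take $K=B\cap\{|x_1|\le1-d\}$. Its perimeter is at most that of $B$, and $|K|\ge\omega-Cd^{(n+1)/2}$. So $\Delta(K)\le Cd^{(n+1)/2}$. Suppose $\mathcal E\subset K-x\subset\lambda\mathcal E$. Then $\mathcal E\subset B$, and a line missing the interior of $\mathcal E$ meets $\lambda\mathcal E$ in length at most $2\sqrt{\lambda^2-1}$. The flat faces of $K$ have diameter at least $2\sqrt d$. Hence $\lambda^2\ge1+d$, and $d_{BM}(K)\ge cd$. So the power $2/(n+1)$ is optimal. ∎
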